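\documentclass[11pt]{amsart}
\usepackage{amssymb}
\newcommand\Z{\mathbb Z}
\newcommand\Q{\mathbb Q}
\newcommand\R{\mathbb R}
\newcommand\n{\mathfrak n}
\newcommand\ep{\varepsilon}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Bx}{Box}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title[Height functions and integrable measure equivalence]{Height functions and integrable measure equivalence rigidity for solvable groups of finite rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Two finitely generated groups are integrably measure equivalent if they admit a measure equivalence coupling whose cocycles have finite first moment. Bowen showed that this relation preserves virtual nilpotence. We prove that an integrable coupling between virtually torsion-free solvable groups of finite rank preserves their height functions. We then show that any group integrably measure equivalent to such a group, for instance to a polycyclic group, is elementary amenable of finite Hirsch length. If it is virtually torsion-free, then it is itself virtually solvable of finite rank.
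\end{abstract}

\maketitle

\section{Introduction}

Gromov's Polynomial Growth Theorem \cite{gr} implies that a finitely generated group quasi-isometric to a nilpotent group is virtually nilpotent. The search for similar theorems about solvable groups of exponential growth has centered on the \emph{height function}, the homomorphism to $\R^k$ which records how a group element expands and contracts the nilpotent radical. Farb and Mosher \cite{fm} obtained rigidity for the Baumslag-Solitar groups $BS(1,m)$ in this way, and Taback and Whyte \cite{twh} for their generalizations $\Gamma(S)=\Z[1/n_1\cdots n_k]\rtimes\Z^k$.

Taback and Wong \cite{two} used heights in the form which is our starting point. If $H$ is quasi-isometric to $\Gamma(S)$, then $H$ virtually inherits the height function as a homomorphism of its own. The kernel is recognized geometrically, as the set of elements whose orbits have bounded height. They deduced that every automorphism of $H$ has infinitely many twisted conjugacy classes.

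Heights are harder to control in polycyclic groups. Eskin, Fisher and Whyte \cite{efw} treated lattices in $Sol$, and Peng \cite{p} a large class of abelian-by-abelian groups. In 2026, OpenAI \cite{o} showed that quasi-isometries of the relevant solvable Lie groups preserve height up to bounded error and a finite group of symmetries. It follows that any group quasi-isometric to a polycyclic group is virtually polycyclic.

Measure equivalence is the ergodic counterpart of quasi-isometry. All countably infinite amenable groups are measure equivalent \cite{ow}, so one asks that the word lengths of the cocycles be integrable. The resulting relation is called \emph{integrable measure equivalence}, or IME. Quasi-isometric amenable groups are IME by a theorem of Shalom \cite{s}. Bader, Furman and Sauer \cite{bfs} proved IME rigidity for hyperbolic lattices. Bowen showed that IME preserves growth, hence virtual nilpotence, and Austin showed that it preserves the asymptotic cone of a nilpotent group; see \cite{a} and its appendix.

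What can be said about a group which is IME to a solvable group of exponential growth? Here the relation is much weaker than quasi-isometry. Delabie, Koivisto, Le Ma\^itre and Tessera \cite{dklt} proved that it preserves the isoperimetric profile, but also that $BS(1,m)$ is IME to the lamplighter group $\Z_m\wr\Z$. Thus $BS(1,60)$ is IME to $A_5\wr\Z$, and finite presentability, Hirsch length and virtual solvability can all be lost. To our knowledge it was not known whether a group IME to $BS(1,2)$, or to a lattice in $Sol$, must be elementary amenable.

In this paper we answer this question for all \emph{solvable groups of finite rank}. By this we always mean the finitely generated virtually solvable subgroups of $GL_n(\Q)$, $n\geq 1$. Equivalently, these are the finitely generated, virtually torsion-free, virtually solvable groups of finite Pr\"ufer rank \cite{lr}. They include all polycyclic groups and the groups $\Gamma(S)$. We first prove that integrable couplings preserve the height function up to a coboundary and a linear isometry (Theorem \ref{thm:height}). In particular, a certain polytope attached to the group is an IME invariant. We then prove our main result, Theorem \ref{thm:main}:

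\smallskip
\emph{If a finitely generated group $H$ is IME to a solvable group of finite rank, then $H$ is elementary amenable of finite Hirsch length. Its quotient by its largest locally finite normal subgroup is a solvable group of finite rank.}
\smallskip

\noindent The lamplighter examples show that the locally finite subgroup cannot be omitted.

Several ingredients come from earlier work. Locally compact models, sublinearity of cocycles and F\o lner sets of linear diameter are used for these groups by Cornulier and Tessera \cite{ct}, following \cite{s}. Studying $H$ through a self-coupling of the known group is Furman's method \cite{f}. For quasi-isometries of Lie groups, \cite{o} also attaches a linear slope to an invariant measure, confines it to a finite group, reads height from volumes in a boundary, and uses amenability to obtain a homomorphism.

The argument of \cite{o} goes on to bound the height error at every point, and deduces polynomial growth of the kernel by counting paths of bounded height. An integrable coupling admits no pointwise bounds. We obtain a coboundary from the Hardy-Littlewood maximal inequality on the boundary, in the spirit of the equality case of the entropy formula \cite{ly}. In place of counting paths, we build approximate subgroups of $H$ and apply the theorem of Breuillard, Green and Tao \cite{bgt}. No result of \cite{o} is used.

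\section{Background on integrable measure equivalence}

Locally compact groups are assumed second countable and compactly generated. We write $|g|$ for word length with respect to a compact symmetric generating set, $B(n)$ for the ball of radius $n$, and $\vol$ for Haar measure. The letter $C$ denotes constants which may change from line to line.

Let a finitely generated group $H$ act on the right on a standard probability space $X$, preserving the measure. Let $G$ be unimodular and let $\alpha:X\times H\to G$ be a Borel cocycle, so that $\alpha(x,\gamma\delta)=\alpha(x,\gamma)\alpha(x\gamma,\delta)$. Then $H$ acts on $X\times G$ by
$$(x,b)\gamma=(x\gamma,\alpha(x,\gamma)^{-1}b).$$
This action commutes with right multiplication by $G$, and both preserve the product measure.

\begin{definition}
A \emph{coupling} of $H$ with $G$ is a triple $(X,\alpha,D)$, where $D\subset X\times G$ is a Borel set of finite measure into which each point of $X\times G$ is moved by exactly one element of $H$. For $y=(x,b)\in D$ and $g\in G$, let $\kappa(y,g)\in H$ be the element moving $(x,bg)$ into $D$. The coupling is \emph{integrable} if for all $\gamma\in H$ and $g\in G$,
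$$\int_X|\alpha(x,\gamma)|\,dx\le C|\gamma|\qquad\text{and}\qquad\int_D|\kappa(y,g)|\,dy\le C|g|.$$
\end{definition}

The group $G$ acts on $(X\times G)/H\cong D$ and preserves its finite measure. For discrete $G$, the existence of an integrable coupling is the usual definition of IME, after discarding a null set. This is an equivalence relation \cite[Appendix A]{bfs}, and commensurable groups are IME.

\begin{lemma}\label{lemma:induce}
Let $\Gamma$ be a cocompact lattice in $\widehat G=G\rtimes T$, where $T$ is compact. If $H$ is IME to $\Gamma$, then $H$ has an integrable coupling with $G$.
\end{lemma}

\begin{proof}
Let $(X_0,\alpha_0,D_0)$ be an integrable coupling with $\Gamma$, and let $D_1$ be a bounded Borel set of representatives for $\Gamma\backslash\widehat G$. Then $D_0D_1$ is a fundamental domain for $H$ in $X_0\times\widehat G=(X_0\times T)\times G$. The new cocycle $\alpha$ differs from $\alpha_0$ by factors in $T$. For $y\in D_0$ and $d\in D_1$ we have $\kappa(yd,g)=\kappa_0(y,g_0)$, where $g_0\in\Gamma$ is determined by $dg\in g_0D_1$ and has length at most $C|g|$.
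\end{proof}

A family of random variables in a locally compact space is \emph{tight} if, for each $\ep>0$, some compact set contains each of them with probability at least $1-\ep$. A cocycle $c$ is tight if the family of all $c(\cdot,g)$ is tight. The first part of the next lemma is due to Moore and Schmidt \cite{ms}.

\begin{lemma}\label{lemma:tight}
\
\begin{enumerate}
\item Let $c$ be a tight $\R^k$-valued cocycle over an ergodic probability preserving action on $Y$. Then there is a measurable $\tau$ such that $c(y,g)=\tau(yg)-\tau(y)$ for each $g$ and almost every $y$.
\item Let $(X,\alpha,D)$ be a coupling with $X$ ergodic, and $\theta:G\to\R^k$ a continuous homomorphism. If $\theta\circ\alpha$ is tight, then $\theta=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let the group act on $Y\times\R^k$ by $(y,w)g=(yg,w+c(y,g))$. Let $f_0$ be the indicator function of the product of $Y$ with a large ball. Its inner products with its translates are bounded away from zero. Hence the vector $f$ of least norm in the closed convex hull of its orbit in $L^2$ is nonzero and invariant. By ergodicity $f(y,\cdot)\neq0$ for almost every $y$. Let $\tau(y)$ be the coordinatewise least median of the measure $f(y,w)^2dw$.

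(2) Write $\theta\alpha(x,\gamma)=\tau(x\gamma)-\tau(x)$. Then $\theta(b)+\tau(x)$ is a function on $(X\times G)/H$ which the action of $g$ translates by $\theta(g)$. This space has finite invariant measure, so $\theta(g)=0$.
\end{proof}

\section{Background on nilpotent groups and approximate groups}
\label{sec:nil}

We use two forms of the Baker-Campbell-Hausdorff formula.

\begin{lemma}\label{lemma:bch}
The following hold in nilpotent Lie algebras of step at most $s$ over $\R$ or $\Q_p$.
\begin{enumerate}
\item If a norm satisfies $\|[X,Y]\|\le C\|X\|\|Y\|$ and $\sigma=\sum_i\|X_i\|$, then
$$\|\log(\exp X_1\cdots\exp X_n)\|\le C'(\sigma+\sigma^s),$$
where $C'$ depends only on $C$, $s$ and the field.
\item For each rational Lie polynomial $P$ there are finitely many indices $i_j$ and rational numbers $q_j$, depending only on $P$ and $s$, such that $\exp P(X_1,\dots,X_n)=\prod_j\exp(q_jX_{i_j})$.
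\end{enumerate}
\end{lemma}

\begin{proof}
The logarithm in (1) is a sum of terms $q[X_{i_1},[\dots,X_{i_j}]]$ with $j\le s$, where $q\in\Q$ depends only on the order pattern of $(i_1,\dots,i_j)$. For (2), work in the free nilpotent Lie algebra over $\Q$. The subgroup generated by the $\exp(\Q X_i)$ fills out each lower central factor, so it is the whole group.
\end{proof}

Let $\widetilde L$ be a simply connected nilpotent Lie group of step $s$. Split its Lie algebra as $\bigoplus\mathfrak l_j$, where $\bigoplus_{i\ge j}\mathfrak l_i$ is the $j$-th term of the lower central series. Guivarc'h \cite{gu} proved that, up to additive and multiplicative constants,
\begin{equation}\label{eq:guiv}
\Big|\exp\sum X_j\Big|\asymp\sum\|X_j\|^{1/j},\qquad X_j\in\mathfrak l_j.
\end{equation}
Consequently $\vol B(2n)\le C\vol B(n)$ for large $n$, in $\widetilde L$ and in its closed cocompact subgroups. Moreover,
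\begin{equation}\label{eq:roots}
|l^{1/m}|\le C(m^{-1/s}|l|+1),\qquad |a^{-n}la^n|=o(n)\ \text{ for fixed }a,l.
\end{equation}
The last estimate holds because the $\mathfrak l_j$-component of $\Ad(a^{-n})\log l$ is $O(n^{j-1})$.

We also use two facts from \cite[Chapter II]{r}. A nilpotent Lie group with simply connected identity component and component group $\Z^k$ is a closed cocompact subgroup of some $\widetilde L$. Continuous homomorphisms from a closed cocompact subgroup of $\widetilde L$ to $\R$ extend uniquely to $\widetilde L$.

A \emph{$K$-approximate subgroup} is a finite symmetric set $\mathcal A\ni1$ such that $\mathcal A^2\subset S\mathcal A$ for a symmetric set $S$ with at most $K$ elements.

\begin{theorem}[\cite{bgt}, Theorem 1.6]\label{thm:bgt}
For each $K$ there is an integer $K'$ with the following property. Any $K$-approximate subgroup of a group is covered by $K'$ left cosets of a subgroup which, modulo a finite normal subgroup, is nilpotent of rank and step at most $K'$.
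\end{theorem}

\begin{corollary}\label{cor:bgt}
Let $\mathcal A_r\ni 1$ be a sequence of finite symmetric subsets of $H$ with $\#\mathcal A_r^5\le K\#\mathcal A_r$. Let $H_1$ be a subgroup, each element of which lies in $\mathcal A_r$ for all large $r$. Then the finitely generated subgroups of $H_1$ are virtually nilpotent, of uniformly bounded Hirsch length.
\end{corollary}

\begin{proof}
A maximal disjoint family of translates $\gamma\mathcal A_r$ with $\gamma\in\mathcal A_r^4$ has at most $K$ members. Hence $\mathcal A_r^2$ is a $2K$-approximate subgroup. Let $K'$ be the constant of Theorem \ref{thm:bgt} for $2K$.

If $S\ni1$ is a finite symmetric subset of $H_1$, then $S^{K'}\subset\mathcal A_r$ for large $r$. So $S^{K'}$ meets at most $K'$ cosets of a subgroup $H_2$ as in the theorem. The increasing sets $S^jH_2$ therefore stabilize at some $j<K'$, and $\langle S\rangle\cap H_2$ has finite index in $\langle S\rangle$. Finally, finitely generated finite-by-nilpotent groups are virtually nilpotent.
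\end{proof}

\section{Solvable groups of finite rank and their models}

Let $S=\{n_1,\dots,n_k\}$ consist of pairwise coprime integers greater than $1$. In $\Gamma(S)$ the $i$-th generator of $\Z^k$ acts by multiplication by $n_i$. This group is a cocompact lattice in $(\R\times\prod_{p\mid n_1\cdots n_k}\Q_p)\rtimes\Z^k$, and its height function is the projection to $\Z^k$. We generalize this picture using a variant of the groups in \cite{ct}.

Below, $v$ ranges over $\infty$ and finitely many primes, and $\n_v$ is a finite dimensional nilpotent Lie algebra over $\Q_v$, where $\Q_\infty=\R$.

\begin{definition}
A \emph{model} is a unimodular locally compact group $G$ with a continuous surjective homomorphism $h:G\to\Z^k$, called the \emph{height function}, satisfying the following conditions.
\begin{enumerate}
\item The kernel $N$ of $h$ is an open subgroup of $\prod_v\exp\n_v$. We have $G=N\Lambda$ for a finitely generated nilpotent subgroup $\Lambda$, which acts on $N$ through automorphisms $\Ad(c)$ of the $\n_v$.
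\item There are $\Lambda$-invariant Lie algebra gradings $\n_v=\bigoplus_\lambda\n_{v,\lambda}$ by linear forms $\lambda$ on $\R^k$. Over a finite extension of $\Q_v$, the action of $\Lambda$ on $\n_{v,\lambda}$ is triangular, and the diagonal entries of $\Ad(c)$ have absolute value $e^{\lambda(h(c))}$.
\item $\Lambda$ acts unipotently on $\n_{\infty,0}$, and $\log(\Lambda\cap N)\subset\bigoplus_v\n_{v,0}$.
\item The \emph{weights}, that is, the $\lambda$ with $d_\lambda=\sum_v\dim\n_{v,\lambda}>0$, span $(\R^k)^*$.
\end{enumerate}
\end{definition}

Unimodularity says that $\sum d_\lambda\lambda=0$. We always give $\R^k$ the \emph{height norm}
$$\|w\|=\tfrac12\sum_\lambda d_\lambda|\lambda(w)|.$$
Its unit ball is a polytope, so its group of linear isometries is finite.

\begin{lemma}\label{lemma:model}
Every solvable group of finite rank is commensurable to a cocompact lattice in $G\rtimes T$, where $G$ is a model and $T$ is compact.
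\end{lemma}

\begin{proof}
We may assume that $\Gamma<GL_n(\Q)$ has connected Zariski closure $\mathbf S$. The group $\mathbf D=[\mathbf S,\mathbf S]$ is unipotent and $\Gamma\cap\mathbf D$ is Zariski dense in it. So every element of $\mathbf D(\Q)$ has a positive power in $\Gamma$. Let $\mathbf C$ be a Cartan subgroup defined over $\Q$. It is nilpotent and $\mathbf S=\mathbf{DC}$ \cite{b}. As $\mathbf D\cap\mathbf C$ is unipotent, $\mathbf S(\Q)=\mathbf D(\Q)\mathbf C(\Q)$.

Write the generators of $\Gamma$ accordingly as $d_ic_i$, and adjoin the $d_i$ to $\Gamma$. The new intersection with $\mathbf D$ is nilpotent of finite rank, and is generated by elements whose $m$-th powers lie in the old one, for a single $m$. Examining its lower central factors shows that the old intersection has finite index in it. We may therefore assume that $\Gamma=(\Gamma\cap\mathbf D)\Lambda$ with $\Lambda$ finitely generated and nilpotent. Pass to a finite index subgroup containing $\Gamma\cap\mathbf D$ so that the diagonal entries in a triangular form of $\Gamma$ generate a torsion-free group.

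Let $F\supset\Gamma\cap\mathbf D$ consist of the elements of $\Gamma$ which act unipotently on the Lie algebra of $\mathbf D$. Then $F$ is torsion-free nilpotent of finite rank, and $\Gamma/F\cong\Z^k$. Let $\n\cong\Q^d$ be the Malcev Lie algebra of $F$. Since $F$ is normally generated by finitely many elements, for a suitable $m$ the module $\Z[1/m]^d$ is $\Gamma$-invariant and contains $\log F$. Put $\n_v=\n\otimes\Q_v$ for $v=\infty$ and for $v\mid m$.

Let $N_f$ be the closure of $F$ in $\prod_{p\mid m}\exp\n_p$, and let $N=\exp\n_\infty\times N_f$. The diagonal copy of $F$ is discrete in $N$. A finitely generated subgroup of $F$ of full rank is cocompact in $\exp\n_\infty$ and has compact open closure in $\prod\exp\n_p$. Hence $N_f$ is open and $F$ is cocompact in $N$. Thus $\Gamma$ is a cocompact lattice in
$$G_0=(N\rtimes\Lambda)/\{(c^{-1},c):c\in\Lambda\cap F\}.$$

As $\Lambda$ is nilpotent, $\n\otimes\overline\Q$ is graded by the generalized eigenspaces of characters $\chi$ of $\Lambda/(\Lambda\cap F)=\Z^k$. Grouping these according to $\log|\chi|_v$ defines the spaces $\n_{v,\lambda}$. The characters are permuted by the Galois group, separate the points of $\Z^k$, and take values which are units away from $m$. The logarithmic embedding of such units in a number field has finite kernel and discrete image. Hence the weights span.

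It remains to remove rotations. Let $\rho(c)$ be the automorphism of $\n_\infty$ acting by $\chi(c)/|\chi(c)|$ on the complex generalized eigenspace of $\chi$. It commutes with $\Ad\Lambda$, fixes $\log(\Lambda\cap F)$, and depends only on the image of $c$ in $\Z^k$. So $\rho$ extends to $G_0$. The compact abelian group $T=\overline{\rho(\Lambda)}$ acts on $G_0$, fixing $\Lambda$ and $N_f$. The subgroup $G=\{(g,\rho(g)^{-1})\}$ of $G_0\rtimes T$ is closed and normal, with complement $T$. Its eigenvalues on $\n_\infty$ are the numbers $|\chi(c)|$, so it is a model.
\end{proof}

Fix a model $G$ and norms on the $\n_v$. The spaces $\n_{v,\lambda}$ with $\lambda\ne0$ generate a subalgebra $\mathfrak e_v$, which is an ideal. Each of these spaces is contracted by an element of $\Lambda$, so its exponential lies in the open subgroup $N$. By Lemma \ref{lemma:bch}(2), $E=\prod\exp\mathfrak e_v$ is contained in $N$. It is normal in $G$.

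Write $N^0=N\cap\prod\exp\n_{v,0}=N^0_\infty\times N^0_f$, so that $G=EN^0\Lambda$. The action of $\Lambda$ on $\n_{p,0}$ is bounded, since $\Lambda$ is finitely generated and acts triangularly with units on the diagonal. Therefore $N^0_f$ is an increasing union of compact open subgroups $J$ normalized by $\Lambda$. Since $G$ is compactly generated, we can choose $J$ so large that
$$L=N^0_\infty J\Lambda\qquad\text{satisfies}\qquad G=EL,\quad L\cap N=N^0_\infty\times J.$$
Each $l\in L$ preserves $\n_{v,\lambda}$, with eigenvalues of absolute value $e^{\lambda(h(l))}$.

The group $L/J$ is nilpotent, so it is closed and cocompact in a simply connected nilpotent Lie group $\widetilde L$. Put $Q=\widetilde L/(E\cap N^0_\infty)$. The homomorphism $G/E\to Q$ is proper with cocompact image. Let $V$ be the vector space $Q/[Q,Q]$ and $\pi:G\to V$ the induced map. A continuous homomorphism $G\to\R$ kills $E$ and $J$, so it factors linearly through $\pi$. In particular $h$ defines a linear surjection $V\to\R^k$, also denoted $h$.

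Let $|\cdot|_L$ be the word length on $L$ for a compact symmetric generating neighborhood of $J$. As generators of $G$ we take this neighborhood and the elements $\exp X$, with $X$ in the unit ball of some $\n_{v,\lambda}$, $\lambda\ne0$. We call such $X$ \emph{root vectors}. Fix $n_0$ so that $B(n_0)$ is a neighborhood of $1$.

Consider a path $1=g_0,\dots,g_m$ whose steps are generators. Let $l_j$ be the product of those of the first $j$ steps which lie in $L$. Then $h(l_j)=h(g_j)$, $|l_j|_L\le j$, and
\begin{equation}\label{eq:path}
g_m=\Big(\prod_j\exp\big(\Ad(l_j)X_j\big)\Big)l_m,
\end{equation}
where the product is over the remaining steps $\exp X_j$.

\begin{lemma}\label{lemma:words}
\
\begin{enumerate}
\item For $u\in E$, the length $|u|$ is comparable to $\log(1+\|\log u\|)$, up to additive and multiplicative constants.
\item Suppose $a_1,\dots,a_m\in L$ and the $\pi(a_i)$ span $V$. Then every $g\in B(n)$ is a product of at most $C$ factors, each of which is a generator or a power $a_i^j$ with $|j|\le Cn$.
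\item For large $n$ there are compact sets $\Phi_n\subset B(Cn)$ of positive measure with $\vol(B(n)\Phi_n)\le C\vol\Phi_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u\in E\cap B(n)$, then \eqref{eq:path}, \eqref{eq:guiv} and Lemma \ref{lemma:bch}(1) give $\|\log u\|\le e^{Cn}$. Conversely, suppose $\|\log u\|\le e^n$. Expand $\log u$ in a basis of brackets of root vectors, and absorb each coefficient into one letter. By Lemma \ref{lemma:bch}(2), $u$ is a product of boundedly many $\exp X$ with $X\in\n_{v,\lambda}$, $\lambda\neq0$ and $\|X\|\le Ce^n$. For $a_i$ as in (2), some $\lambda(h(a_i))$ is nonzero. So $\exp X$ is the conjugate of a generator by some $a_i^j$ with $|j|\le Cn$. This proves (1), and it proves (2) for elements of $E$.

For (2) it now suffices to show that an element of $Q$ of length at most $n$ is within bounded distance of a product of boundedly many such powers. Induct on the step $s$ of $Q$. By induction we may assume that the element lies in the last term of the lower central series, where its logarithm has norm at most $Cn^s$. Up to bounded error it is a product of powers $c^j$, $|j|\le Cn^s$, of finitely many fixed $s$-fold commutators $c$ of the $a_i$. Write $j$ as a sum of boundedly many products $j_1\cdots j_s$ with $|j_i|\le Cn$. Each $c^{j_1\cdots j_s}$ is a commutator of powers of the $a_i$ with these exponents.

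For (3), let $W=E\cap B(4n)$. By (1) and Lemma \ref{lemma:bch}(1), $W^{n+1}$ lies in $B(Cn)$ and has Haar measure at most $e^{Cn}$ in $E$. So $\vol_EW^{j+1}\le C\vol_EW^j$ for some $1\le j\le n$. Put $\Phi_n=B(n)W^j$. This set contains $gW^j$ for $g\in B(n)$, while $B(n)\Phi_n\cap gE\subset gW^{j+1}$ for $g\in B(2n)$. Now integrate over $G/E$, where large balls are doubling.
\end{proof}

We next describe the boundaries of $G$. Call $w\in\R^k$ \emph{regular} if no nonzero weight vanishes on it, and call $a\in L$ regular if $h(a)$ is. The components of the set of regular vectors are the \emph{chambers}. For regular $w$, put
$$U_w=\prod_v\exp\bigoplus_{\lambda(w)<0}\n_{v,\lambda},\qquad P_w=U_{-w}N^0\Lambda,\qquad \Delta_w=-\sum_{\lambda(w)<0}d_\lambda\lambda.$$
These depend only on the chamber of $w$. On that chamber $\Delta_w$ agrees with the height norm. The norm is the maximum of the forms $\Delta_w$, so these forms span $(\R^k)^*$.

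Multiplication $U_w\times P_w\to G$ is a homeomorphism, as one sees along the lower central series of the graded algebras $\n_v$. We identify $\partial_w=G/P_w$ with $U_w$ and write $o$ for its base point. The group $N$ acts on it by measure preserving polynomial maps, and $L$ acts by conjugation. Hence Haar measure $m$ on $U_w$ satisfies
\begin{equation}\label{eq:scale}
m(gO)=e^{-\Delta_w(h(g))}m(O),\qquad O\subset\partial_w.
\end{equation}

\begin{lemma}\label{lemma:boundary}
Let $w$ be regular.
\begin{enumerate}
\item If $a\in L$ has height in the chamber of $w$ and $p\in P_w$, then $|a^{-n}pa^n|=o(n)$ as $n\to+\infty$.
\item If $|g_n^{-1}g_{n+1}|=o(n)$ and $h(g_n)/n\to w$, then there is $\xi\in\partial_w$ such that $g_nb_no\to\xi$ whenever $|b_n|=o(n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements $p$ satisfying (1) form a subgroup. It contains $L$ by \eqref{eq:roots}. It contains $U_{-w}$ and $N^0_f$, for which the conjugates are bounded.

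For (2), work in the factor of $\partial_w$ at one place $v$. The constants and the $G$-translates of the exponential coordinates span a finite dimensional space of polynomials. Identify a point with evaluation at that point. Differences of points then lie in the annihilator $W$ of the constants in the dual space.

The group $N$ acts unipotently on $W$ and $G/N$ is abelian, so $G$ acts triangularly over a finite extension. Since $\Lambda$ acts linearly on the coordinates, each diagonal character has absolute value $e^{\theta\circ h}$, with $\theta$ a nonempty sum of weights negative at $w$. Choose $\delta>0$ with $\theta(w)\le-\delta$ for all these $\theta$.

Write $g_n$ as the product of its increments, and let $d=\dim W$. An entry of its matrix on $W$ is a sum of $O(n^d)$ terms. Each term is a product of at most $d$ off-diagonal entries of increments, each of size at most $e^{o(n)}$, and at most $d+1$ runs of diagonal entries. A run from time $i$ to time $j\le n$ has absolute value at most $e^{-\delta(j-i)+o(n)}$. Thus $g_n$ has norm at most $e^{-\delta n+o(n)}$ on $W$. Since $\|bo-o\|\le e^{C|b|}$, both $g_{n+1}o-g_no$ and $g_nb_no-g_no$ tend to zero exponentially.
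\end{proof}

Finally we construct large subsets of $G$ which have bounded height and are almost closed under multiplication. Put $\mathfrak m_\infty=\n_\infty$ and $\mathfrak m_p=\mathfrak e_p$. Let $\mathfrak m=\bigoplus\mathfrak m_v$ and $M=\exp\mathfrak m$. Then $M$ is closed and normal in $G$, and $N=MJ$. For $w\in\Z^k$ choose $c_w\in\Lambda$ with $h(c_w)=w$ and $|c_w|_L\le C\|w\|$.

For a large integer $r$, consider the vectors
\begin{equation}\label{eq:letters}
\begin{gathered}
\Ad(c_w)X\quad(X\text{ a root vector},\ \|w\|\le r),\\
\log\zeta\quad(\zeta\in N^0_\infty,\ |\zeta|_L\le r),
\end{gathered}
\end{equation}
together with all their iterated brackets $[X_1,[\dots,X_j]]$. Let $\|\cdot\|_r$ be the norm on $\mathfrak m_v$ whose unit ball is their convex hull if $v=\infty$, and their $\Z_p$-span if $v=p$. On $\mathfrak m$ take the maximum over $v$. Define
$$\Bx_r(t)=\{\exp(X)g: X\in\mathfrak m,\ \|X\|_r\le t,\ |g|\le t\}.$$
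A path $1=g_0,\dots,g_m$ is \emph{$t$-admissible} if $m\le tr$, $\|h(g_m)\|\le t$, and there is an index $j_0$ such that
$$\|h(g_j)\|\le r+t-|j-j_0|/t\qquad\text{for all }j.$$

\begin{lemma}\label{lemma:box}
For $t\ge1$ and large $r$ the following hold, with constants independent of $r$.
\begin{enumerate}
\item $\Bx_r(t)^2\cup\Bx_r(t)^{-1}\subset\Bx_r(C(t))$.
\item $\vol\Bx_r(t)\le C(t)\vol\Bx_r(n_0)$.
\item Any compact subset of $\{g:\|h(g)\|\le t\}$ lies in $\Bx_r(C(t))$ once $r$ is large enough.
\item Any $t$-admissible path ends in $\Bx_r(C(t))$.
\item Every element of $\Bx_r(n_0)$ is a product of at most $C$ factors of three kinds: generators; elements $\zeta\in N^0_\infty$ with $|\zeta|_L\le Cr$; and elements $c_wuc_w^{-1}$ with $\|w\|\le r$ and $u\in E\cap B(C)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Jacobi identity gives $\|[X,Y]\|_r\le C\|X\|_r\|Y\|_r$. Taking roots as in \eqref{eq:roots} gives
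\begin{equation}\label{eq:neutral}
\|\log\zeta\|_r\le C(t)\qquad\text{if }\zeta\in N^0_\infty,\ |\zeta|_L\le tr.
\end{equation}
For such $\zeta$, the operator $\Ad(\zeta)$ therefore has $\|\cdot\|_r$-norm at most $C(t)$. We claim that there is $\delta>0$ such that, for root vectors $X$, $l\in L$ and $j\geq0$,
\begin{equation}\label{eq:decay}
\|\Ad(l)X\|_r\le C(t)e^{-\delta j}\qquad\text{if }|l|_L\le tr,\ \|h(l)\|\le r+t-j.
\end{equation}
For $j=0$, write $l=\zeta c_wl'$ with $\|w\|\le r$, $|l'|_L\le C(t)$ and $\zeta\in N^0_\infty$. Then $|\zeta|_L\le C(t)r$, and the estimate follows. For general $j$ and $X\in\n_{v,\lambda}$, fix $c\in\Lambda$ with $\lambda(h(c))>0$ and put $n=\lfloor j/\|h(c)\|\rfloor$. Apply the case $j=0$ to $lc^n$, noting that $\|\Ad(c^{-n})X\|\le Ce^{-\delta j}$.

By \eqref{eq:decay} with $l=1$, the norm $\|X\|_r$ of a root vector tends to $0$ as $r\to\infty$. The same is clear on $\n_{\infty,0}$. Hence $\|\cdot\|_r\to0$ uniformly on compact subsets of $\mathfrak m$, and (3) follows from $N=MJ$.

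Every generator of $G$ acts on $(\mathfrak m,\|\cdot\|_r)$ with bounded norm. For generators in $L$, apply \eqref{eq:neutral} and \eqref{eq:decay} to the vectors \eqref{eq:letters}. For the others, use the bracket estimate. Together with Lemma \ref{lemma:bch}(1), this proves (1).

Let $v_r$ be the measure of the unit ball of $\|\cdot\|_r$. By (1), each coset of $M$ meets $\Bx_r(t)$ inside a translate of $\exp\{X:\|X\|_r\le C(t)\}$, which has measure at most $C(t)v_r$. Only cosets meeting $B(t)$ occur. Each coset meeting $B(n_0)$ meets $\Bx_r(n_0)$ in measure at least $v_r/C$. Integrating over $G/M$ gives (2).

For (4), use \eqref{eq:path}. By \eqref{eq:decay},
$$\sum_j\|\Ad(l_j)X_j\|_r\le C(t)\sum_je^{-\delta|j-j_0|/t}\le C(t).$$
Also $l_m=\zeta l'$ with $\zeta\in N^0_\infty$, $|\zeta|_L\le C(t)r$ and $|l'|\le C(t)$. Apply \eqref{eq:neutral} and Lemma \ref{lemma:bch}(1).

For (5), a vector in the unit ball of $\mathfrak m_v$ is a combination of at most $\dim\mathfrak m_v+1$ brackets of vectors \eqref{eq:letters}, with coefficients of absolute value at most $1$. This is Carath\'eodory's theorem over $\R$ and Nakayama's lemma over $\Q_p$. By Lemma \ref{lemma:bch}(2), its exponential is a product of boundedly many $\exp(\sigma Y)$, with $Y$ as in \eqref{eq:letters} and $|\sigma|_v\le C$.
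\end{proof}

\section{Integrable couplings preserve the height function}
\label{sec:height}

Let $(X,\alpha,D)$ and $(X',\alpha',D')$ be integrable couplings of one group $H$ with models $G$ and $G'$. Objects attached to $G'$ carry a prime, except that we write $h$, $\pi$, $|\cdot|$ and $\|\cdot\|$ for both groups. In this section we compare $h\alpha$ with $h\alpha'$.

Regard both cocycles as defined over $Z=X\times X'$. Put $Y=(Z\times G)/H\cong D\times X'$, and write $[z,b]$ for its points. Define $F_z:G\to G'$ by $F_z(b)=\alpha'(z,\gamma)$, where $\gamma$ moves $(z,b)$ into $D\times X'$. Then for all $\gamma\in H$,
\begin{equation}\label{eq:equiv}
F_z(\alpha(z,\gamma)b)=\alpha'(z,\gamma)F_{z\gamma}(b).
\end{equation}
Hence $\beta([z,b],g)=F_z(b)^{-1}F_z(bg)$ is a well-defined cocycle $Y\times G\to G'$. If $y=[z,b]$ and $g=b^{-1}\alpha(z,\gamma)b_1$, then
\begin{equation}\label{eq:transfer}
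yg=[z\gamma,b_1],\qquad\beta(y,g)=F_z(b)^{-1}\alpha'(z,\gamma)F_{z\gamma}(b_1).
\end{equation}
Exchanging the two couplings gives $Y'$, $F'_z$ and $\beta':Y'\times G'\to G$.

An ergodic $H$-invariant probability measure $\mu$ on $Z$ induces ergodic invariant measures $\nu$ on $Y$ and $\nu'$ on $Y'$. Call $\mu$ \emph{integrable} if these are finite and
$$\int|\beta(y,g)|\,d\nu\le C|g|,\qquad\int|\beta'(y',g')|\,d\nu'\le C|g'|.$$

Almost every ergodic component of the product measure on $Z$ is integrable. Indeed, on $D\times X'$ we have
\begin{equation}\label{eq:product}
\beta((y,x'),g)=\alpha'(x',\kappa(y,g)),
\end{equation}
so the bounds hold for the product measure by independence. For almost every component, the measurable subadditive function $g\mapsto\int|\beta(y,g)|\,d\nu$ is then finite almost everywhere, and hence bounded on compact sets. The same applies to $\beta'$.

We fix an integrable $\mu$, and normalize $\nu$ and $\nu'$ to be probability measures.

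\begin{theorem}\label{thm:height}
There is a bijective linear isometry $I:\R^k\to\R^{k'}$ of the height norms such that the cocycles
$$h\beta(y,g)-Ih(g)\qquad\text{and}\qquad h\alpha'(z,\gamma)-Ih\alpha(z,\gamma)$$
are tight, and hence are coboundaries.
\end{theorem}

We first find the linear part. The map $g\mapsto\int\pi\beta(y,g)\,d\nu$ is a measurable homomorphism, so it equals $A\pi(g)$ for a linear map $A:V\to V'$. Define $A':V'\to V$ in the same way. Put
$$\omega(y,g)=\pi\beta(y,g)-A\pi(g),$$
and measure it in any fixed norm on $V'$.

\begin{lemma}\label{lemma:drift}
\
\begin{enumerate}
\item If $a\in L$ is regular, then $\omega(y,a^n)=o(|n|)$ almost everywhere as $n\to\pm\infty$.
\item There is $C_0\ge1$ such that for every $\ep>0$,
$$\lim_{n\to\infty}\ \sup_{|g|\le n}\nu\{y:\|\omega(y,g)\|>\ep n\ \text{ or }\ |\beta(y,g)|>C_0n\}=0.$$
\end{enumerate}
\end{lemma}

\begin{proof}
By the theorems of Birkhoff and Kingman, $\omega(\cdot,a^n)/n$ and $|\beta(\cdot,a^n)|/|n|$ converge almost everywhere and in $L^1$ to $a$-invariant functions. The limits are the same for $n\to+\infty$ and $n\to-\infty$, because $\beta(y,a^{-n})=\beta(ya^{-n},a^n)^{-1}$. Now
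$$\beta(y,p)\beta(yp,a^n)=\beta(y,a^n)\beta(ya^n,a^{-n}pa^n).$$
By Lemma \ref{lemma:boundary}(1) and integrability, both limits are invariant under $P_{h(a)}$ and under $P_{-h(a)}$. These subgroups generate $G$, so the limits are constant. The first has mean zero, which proves (1). For (2), apply Lemma \ref{lemma:words}(2) with regular $a_i$, and use the cocycle identity and the invariance of $\nu$.
\end{proof}

\begin{lemma}\label{lemma:inverse}
The maps $A$ and $A'$ are inverse to each other.
\end{lemma}

\begin{proof}
We need a version of Lemma \ref{lemma:drift}(2) in which $g$ may depend on $y$. Fix $\ep>0$. With $\Phi_n$ as in Lemma \ref{lemma:words}(3), let $Y_n$ be the set of $y$ such that
$$\vol\{f\in B(n)\Phi_n:\|\omega(y,f)\|>\ep n\}<\tfrac12\vol\Phi_n.$$
Then $\nu(Y_n)\to1$ by Lemma \ref{lemma:drift}(2) and Markov's inequality. If $y,yg\in Y_n$ and $|g|\le n$, some $f\in\Phi_n$ satisfies both $\|\omega(y,gf)\|\le\ep n$ and $\|\omega(yg,f)\|\le\ep n$. Therefore
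\begin{equation}\label{eq:strong}
\|\omega(y,g)\|\le2\ep n\qquad\text{whenever }y,yg\in Y_n,\ |g|\le n.
\end{equation}

Let $a\in L'$ be regular. Choose $y'=(z,b')$ at random in the fundamental domain representing $Y'$, and let $(z\gamma,b'_1)$ be the representative of $y'a^n$. Then
$$\alpha(z,\gamma)=\beta'(y',a^n),\qquad\alpha'(z,\gamma)=b'a^n(b_1')^{-1}.$$
Choose $b,b_1\in B(n_0)\subset G$ uniformly and independently, and define $y$ and $g$ as in \eqref{eq:transfer}. The triples $(z,b',b)$ and $(z\gamma,b_1',b_1)$ have the same law, which does not depend on $n$. In particular $y$ and $yg$ have a fixed law, absolutely continuous with respect to $\nu$.

By \eqref{eq:transfer}, the random variables $\pi\beta(y,g)-n\pi(a)$ form a tight family. By Lemma \ref{lemma:drift} for $\beta'$, we have $|g|\le Cn$ with probability tending to $1$, and $\pi(g)/n\to A'\pi(a)$ in probability. Hence $\omega(y,g)/n\to\pi(a)-AA'\pi(a)$ in probability. This limit is zero by \eqref{eq:strong}, applied at scale $Cn$. The vectors $\pi(a)$ span $V'$, so $AA'$ is the identity. The same holds for $A'A$ by symmetry.
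\end{proof}

The next lemma improves a sublinear error to a tight one.

\begin{lemma}\label{lemma:maximal}
Let $a\in L$ be such that $w=h(a)$ and $w'=hA\pi(a)$ are regular, and put
$$s(y,g)=\Delta'_{w'}(h\beta(y,g))-\Delta_w(h(g)).$$
Then $\|w'\|\ge\|w\|$. If equality holds, the family $s(\cdot,a^n)$, $n\in\Z$, is tight.
\end{lemma}

\begin{proof}
We begin by constructing maps $\partial'_{w'}\to\partial_w$. The subgroup $\pi(L')$ is cocompact in $V'$. So by Lemma \ref{lemma:inverse} there is $c\in L'$ such that $h(c)$ is in the chamber of $w'$ and $hA'\pi(c)$ is in the chamber of $w$. Integrability gives $|\beta'(y'c^n,c)|=o(n)$ almost everywhere. By Lemmas \ref{lemma:drift}(1) and \ref{lemma:boundary}(2), the limit
$$\xi_z(b')=\lim_{n\to\infty}F'_z(b'c^n)o\in\partial_w$$
exists for almost every $(z,b')$.

Let $p\in P'_{w'}$ and $y'=[z,b']$. The distance from $F'_z(b'c^n)$ to $F'_z(b'pc^n)$ is $|\beta'(y'c^n,c^{-n}pc^n)|$. Its integral over $Y'$ is $o(n)$, so along a subsequence it is $o(n)$ almost everywhere. Thus $\xi_z(b'p)=\xi_z(b')$ almost everywhere. By Fubini's theorem, for almost every $z$ the map $\xi_z$ descends to an almost everywhere defined map $\psi_z:\partial'_{w'}\to\partial_w$.

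Equation \eqref{eq:equiv} for $F'$ gives $\psi_z(\alpha'(z,\gamma)\xi)=\alpha(z,\gamma)\psi_{z\gamma}(\xi)$. So $\psi_y(\xi)=b^{-1}\psi_z(F_z(b)\xi)$ depends only on $y=[z,b]$, and
\begin{equation}\label{eq:psi}
\psi_y(\beta(y,g)\xi)=g\psi_{yg}(\xi).
\end{equation}

Fix a compact neighborhood $O'$ of the base point of $\partial'_{w'}$. Given $0<\ep<1$, choose a compact neighborhood $O$ of $1$ in $U_w=\partial_w$ so large that
$$Y_1=\{y:m'(O'\cap\psi_y^{-1}O)\ge\tfrac12m'(O')\}$$
has measure at least $1-\ep$. We claim that for almost every $y$,
\begin{equation}\label{eq:inf}
\tau(y)=\inf\{s(y,a^n):n\ge0,\ ya^n\in Y_1\}>-\infty.
\end{equation}

Put $O_n=a^nOa^{-n}$. Conjugation by $a$ contracts $U_w$, so the $O_n$ with $n\geq 0$ lie in one compact set $\widetilde O$. For any finite measure $\eta$ on $U_w$ we have the maximal inequality
\begin{equation}\label{eq:hl}
m\Big\{u:\sup_{n\ge0}\frac{\eta(uO_n)}{m(O_n)}>t\Big\}\le\frac{C\eta(U_w)}{t}.
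\end{equation}
To see this, choose a maximal disjoint family $u_iO_{n_i}$ among the sets with ratio greater than $t$, greedily in order of increasing $n$. The set in \eqref{eq:hl} is covered by the sets $u_ia^{n_i}O\widetilde O^{-1}a^{-n_i}$, whose measures are $Cm(O_{n_i})$.

For almost every $y$ and almost every $u\in U_w$, Lemmas \ref{lemma:drift}(1) and \ref{lemma:boundary}(2) show that $\bigcup_{n\ge0}\beta(y,ua^n)O'$ is bounded. So it lies in some member $O'_j$ of a fixed compact exhaustion of $\partial'_{w'}$. Let $\eta_j$ be the image under $\psi_y$ of the restriction of $m'$ to $O'_j$. If $yua^n\in Y_1$, then \eqref{eq:psi} and \eqref{eq:scale} give
$$\frac{\eta_j(uO_n)}{m(O_n)}\ge\frac{m'(\beta(y,ua^n)O')}{2m(O_n)}=\frac{m'(O')}{2m(O)}\,e^{-s(y,u)-s(yu,a^n)}.$$
By \eqref{eq:hl}, for almost every $u$ the left side is bounded in $n$, for each $j$. Thus \eqref{eq:inf} holds at $yu$ for almost every $(y,u)$. Since $\nu$ is $U_w$-invariant, the claim follows.

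Let $Y_2$ be the $a$-invariant set of points whose forward orbit visits $Y_1$ infinitely often. By Poincar\'e recurrence $\nu(Y_2)\ge1-\ep$. We have $s(y,a^n)/n\to\|w'\|-\|w\|$ almost everywhere, so \eqref{eq:inf} forces $\|w'\|\ge\|w\|$.

Suppose that equality holds. On $Y_2$ the function $\tau$ is finite almost everywhere, and by its definition
$$f(y)=s(y,a)+\tau(ya)-\tau(y)\ge0.$$
The Birkhoff averages of $f$ equal $(s(y,a^n)+\tau(ya^n)-\tau(y))/n$, which tends to $0$ in probability. The ergodic theorem applied to $\min(f,1)$ gives $f=0$. Hence $s(y,a^n)=\tau(y)-\tau(ya^n)$ on $Y_2$ for all $n\in\Z$. As $\ep$ is arbitrary, the family is tight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Since $A$ is invertible, the set of $\mathbf v\in V$ with $h\mathbf v$ and $hA\mathbf v$ regular is the complement of finitely many hyperplanes. The rays through $\pi(L)$ are dense in $V$. So Lemma \ref{lemma:maximal} gives $\|hA\mathbf v\|\ge\|h\mathbf v\|$ for all $\mathbf v$. The same inequality for $A'=A^{-1}$ gives equality. Hence $hA=Ih$ for a bijective linear isometry $I$.

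Given a chamber of $\R^{k'}$, choose $w'=Iw$ in it with $w$ regular. Then $\Delta_w=\Delta'_{w'}\circ I$, since both agree with the norm near $w$. Choose $a_1,\dots,a_m\in L$ such that the $\pi(a_i)$ span $V$, and $h(a_i)$ and $Ih(a_i)$ lie in the chambers of $w$ and $w'$. By Lemma \ref{lemma:maximal}, the cocycle $\Delta'_{w'}(h\beta-Ih)$ is tight on each $\langle a_i\rangle$. By integrability it is tight on the generators. Lemma \ref{lemma:words}(2) shows that it is tight on $G$. The forms $\Delta'_{w'}$ span, so $h\beta-Ih$ is tight.

By Lemma \ref{lemma:tight}(1), $h\beta-Ih$ is the coboundary of a function $\tau$ on $Y$. Put $\tau_1(z,b)=\tau([z,b])-hF_z(b)+Ih(b)$. By \eqref{eq:transfer},
$$h\alpha'(z,\gamma)-Ih\alpha(z,\gamma)=\tau_1(z\gamma,b_1)-\tau_1(z,b)$$
for almost every $(z,b,b_1)$. Taking $b$ and $b_1$ uniform in $B(n_0)$ shows that this cocycle is tight as well.
\end{proof}

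Lemmas \ref{lemma:induce} and \ref{lemma:model} now give an invariant.

\begin{corollary}\label{cor:norm}
If two solvable groups of finite rank are IME, then the height norms of their models are linearly isometric.
\end{corollary}

For $\Gamma(S)$, in the coordinates $x_i=w_i\log n_i$, the height norm is $\frac12(|\sum x_i|+\sum|x_i|)$. When $k=2$ its unit ball is a hexagon. For $BS(1,n_1)\times BS(1,n_2)$ the norm is $|x_1|+|x_2|$, so these two groups are not IME. In the same way, the semidirect product of the integers of a totally real cubic field with its units is not IME to a product of two lattices in $Sol$.

\section{Integrably equivalent groups are elementary amenable}

We now transfer the height function to an arbitrary group $H$ with an integrable coupling to a model $G$. As in \cite{two}, we obtain a homomorphism on a subgroup of finite index whose kernel consists of elements of bounded height, here in the sense of probability. To identify that kernel, we show that the boxes of Lemma \ref{lemma:box} define approximate subgroups of $H$. We conclude with the following structure theorem.

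\begin{theorem}[\cite{hl}, \cite{w}]\label{thm:hl}
Let $H$ be elementary amenable of finite Hirsch length. Then the quotient of $H$ by its largest locally finite normal subgroup is virtually torsion-free and virtually solvable, of finite Pr\"ufer rank.
\end{theorem}

The first step is to show that self-couplings preserve boxes.

\begin{lemma}\label{lemma:control}
In the setting of Section \ref{sec:height}, suppose that $G'=G$. Then
$$\lim_{t\to\infty}\ \limsup_{r\to\infty}\ \sup_{g\in\Bx_r(n_0)}\nu\{y:\beta(y,g)\notin\Bx_r(t)\}=0.$$
\end{lemma}

\begin{proof}
Call a sequence of subsets of $G$, indexed by $r$, \emph{controlled} if it satisfies this conclusion in place of $\Bx_r(n_0)$. Finite unions and products of controlled sequences are controlled, by the cocycle identity and Lemma \ref{lemma:box}(1). It therefore suffices to treat the three kinds of factors in Lemma \ref{lemma:box}(5). Generators are controlled by Markov's inequality.

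Let $C_1\ge1$ bound the norms of the heights of the generators. Call $g$ \emph{short} if $|g|\le r/(4C_0C_1)$. By Lemma \ref{lemma:drift}(2), with probability tending to $1$ uniformly over short $g$, we have $|\beta(y,g)|\le r/(4C_1)$. The height then changes by at most $r/4$ along a geodesic to $\beta(y,g)$.

If $\zeta\in N^0_\infty$ is short, then $h\beta(\cdot,\zeta)$ is also tight, by Theorem \ref{thm:height}. So this geodesic is $t$-admissible with probability close to $1$ when $t$ and $r$ are large. By Lemma \ref{lemma:box}(4), such elements are controlled. By \eqref{eq:roots}, each factor of the second kind is a bounded power of such an element.

For the third kind, fix a small $\delta\in(0,\frac12)$. Fix finitely many regular $a\in L$ whose normalized heights $h(a)/\|h(a)\|$ are $\delta$-dense in the unit sphere, and let $c=\frac12\min\|h(a)\|$. Given $w\ne0$ with $\|w\|\le r$, take $a$ with direction $\delta$-close to that of $w$, and let $n=\lfloor\|w\|/\|h(a)\|\rfloor$. Then
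\begin{equation}\label{eq:inward}
\|w-jh(a)\|\le r-cj\quad(0\le j\le n),\qquad\|w-nh(a)\|\le\delta r+C.
\end{equation}
If $\delta$ is small enough, then $l=c_{w-nh(a)}$ is short for large $r$. We have $c_w\in\zeta la^nJ$, where $\zeta\in N^0_\infty$ and $|\zeta|_L\le Cr$. So it remains to control the elements
$$g=la^nua^{-n}l^{-1},\qquad u\in E\cap B(C).$$

Let $Y_R$ be the set of $y$ such that, for each of our elements $a$ and all $j\ge0$,
\begin{gather*}
\|h\beta(y,a^{-j})+jIh(a)\|+C_1|\beta(ya^{-j},a^{-1})|\le R+cj/2,\\
\sum_{i=0}^j|\beta(ya^{-i},a^{-1})|\le R(j+1).
\end{gather*}
By Lemma \ref{lemma:drift}(1) and the ergodic theorem, $\nu(Y_R)\to1$ as $R\to\infty$. Put $y_1=yla^n$ and $y_2=y_1u$. Given $\ep>0$, Theorem \ref{thm:height} lets us choose $R$ so that, for all large $r$ and all such $g$, the following hold with probability at least $1-\ep$:
\begin{gather*}
y_1,y_2\in Y_R,\qquad|\beta(y_1,u)|\le R,\qquad|\beta(y,l)|,\ |\beta(yg,l)|\le r/(4C_1),\\
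\|h\beta(y,la^n)-Iw\|\le R,\qquad\|h\beta(y,g)\|\le R.
\end{gather*}

For such $y$, apply $\beta(y,\cdot)$ to the sequence
$$1,\ l,\ la,\ \dots,\ la^n,\ la^nu,\ la^nua^{-1},\ \dots,\ gl,\ g,$$
and join consecutive images by geodesics. The resulting path has length at most $C(R)r$, and its endpoint has height of norm at most $R$. Let $j_0$ be the index of the vertex $\beta(y,la^n)$.

Consider a vertex on a geodesic corresponding to the step from $y_ia^{-j}$ to $y_ia^{-j-1}$, where $i=1,2$. Its index is within $R(j+2)$ of $j_0$. Since $I$ is an isometry, \eqref{eq:inward} shows that its height has norm at most $r+C(R)-cj/2$. On the middle geodesic, of length at most $R$, the bound is $r+C(R)$. On the first and last geodesics it is $r/4+R$. The path is therefore $t$-admissible for some $t$ independent of $r$, $g$ and $y$. Lemma \ref{lemma:box}(4) finishes the proof.
\end{proof}

We can now prove the main theorem.

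\begin{theorem}\label{thm:main}
Let $\Gamma$ be a solvable group of finite rank and $H$ any finitely generated group integrably measure equivalent to $\Gamma$. Then $H$ is elementary amenable of finite Hirsch length. The quotient of $H$ by its largest locally finite normal subgroup is a solvable group of finite rank.
\end{theorem}

\begin{proof}
Amenability is a measure equivalence invariant, so $H$ is amenable. By Lemmas \ref{lemma:model} and \ref{lemma:induce}, $H$ has an integrable coupling $(X,\alpha,D)$ with a model $G$. We apply Section \ref{sec:height} to two copies of this coupling.

\begin{lemma}\label{lemma:hom}
There are a normal subgroup $H_0$ of finite index in $H$ and a homomorphism $\chi:H_0\to\R^k$ such that the family $h\alpha(\cdot,\gamma)$, $\gamma\in\ker\chi$, is tight.
\end{lemma}

\begin{proof}
Let $I(x,x')$ be the isometry which Theorem \ref{thm:height} attaches to the ergodic component of $(x,x')\in X^2$. It is $H$-invariant and takes values in a finite group. It is measurable because $A$ is defined by integrals. By dominated convergence over the components, the family
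\begin{equation}\label{eq:pair}
h\alpha(x',\gamma)-I(x,x')h\alpha(x,\gamma),\qquad\gamma\in H,
\end{equation}
is tight on $X^2$.

Almost every ergodic component of $X^3$ projects to three integrable components of $X^2$. On such a component the cocycle
$$\big(I(x,x'')-I(x',x'')I(x,x')\big)h\alpha(x,\gamma)$$
is tight. Lemma \ref{lemma:tight}(2) gives $I(x,x'')=I(x',x'')I(x,x')$ almost everywhere. Fixing a typical first variable, we obtain $I(x,x')=I_0(x')I_0(x)^{-1}$ for a measurable function $I_0$ from $X$ to the finite isometry group.

Since $I$ is $H$-invariant, $I_0(x)^{-1}I_0(x\gamma)$ is almost everywhere independent of $x$. This defines a homomorphism from $H$ to a finite group. Let $H_0$ be its kernel.

The function $c(x,\gamma)=I_0(x)^{-1}h\alpha(x,\gamma)$ is a cocycle for $H_0$. By \eqref{eq:pair}, the differences $c(x',\gamma)-c(x,\gamma)$ are tight for independent $x$ and $x'$. So if $q(\gamma)$ is a coordinatewise median of $c(\cdot,\gamma)$, the family $c(\cdot,\gamma)-q(\gamma)$ is tight. The cocycle identity then shows that $q(\gamma\delta)-q(\gamma)-q(\delta)$ is bounded. Averaging $q(\gamma\delta)-q(\delta)$ over $\delta$ with an invariant mean gives a homomorphism $\chi$ at bounded distance from $q$.
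\end{proof}

For $\gamma\in H$, let $p_{r,t}(\gamma)$ be the measure of $\{x\in X:\alpha(x,\gamma)\in\Bx_r(t)\}$. Write $b_r=\vol\Bx_r(n_0)$.

\begin{lemma}\label{lemma:count}
\
\begin{enumerate}
\item For each $t$ and all large $r$, $\#\{\gamma:p_{r,t}(\gamma)\ge\frac12\}\le C(t)b_r$.
\item For some $t$ and all large $r$, $\#\{\gamma:p_{r,t}(\gamma)\ge\frac9{10}\}\ge b_r/C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $W$ be the intersection of $X\times B(n_0)$ with the union of finitely many, say $K$, of the $H$-translates of $D$. Choose these so that $W$ has measure at least $\frac34\vol B(n_0)$. If $p_{r,t}(\gamma)\ge\frac12$, then the set
$$W_\gamma=\{(x,b):\alpha(x,\gamma)\in\Bx_r(t),\ (x,b)\gamma\in W\}$$
has measure at least $\frac14\vol B(n_0)$. These sets lie in $X\times\Bx_r(t+n_0)$, and no point belongs to more than $K$ of them. Apply Lemma \ref{lemma:box}(2).

(2) Choose $y\in D$ and $g\in\Bx_r(n_0)$ uniformly and independently, and put $\gamma=\kappa(y,g)$. By \eqref{eq:product}, the expectation of $1-p_{r,t}(\gamma)$ is the probability that $\beta((y,x'),g)\notin\Bx_r(t)$ for an independent $x'\in X$. Apply Lemma \ref{lemma:control} to almost every ergodic component of $X^2$, and integrate using Fatou's lemma and dominated convergence. We obtain $t$ such that this expectation is at most $\frac1{100}$ for all large $r$. Then $p_{r,t}(\gamma)\ge\frac9{10}$ with probability at least $\frac9{10}$.

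Choose $R$ so that $D_R=D\cap(X\times B(R))$ carries at least $\frac9{10}$ of the measure of $D$. If $y=(x,b)$, then the point $yg=(x\gamma,\alpha(x,\gamma)^{-1}bg)$ is uniformly distributed in $D$. So it lies in $D_R$ with probability at least $\frac9{10}$. For given $y$ and a given value of $\gamma$, this event confines $g$ to a translate of $B(R)$. Therefore
$$\tfrac8{10}\le\#\{\gamma:p_{r,t}(\gamma)\ge\tfrac9{10}\}\cdot\vol B(R)/b_r.$$
\end{proof}

We return to the proof of the theorem. By Lemma \ref{lemma:hom} there is $R$ such that, for every $\gamma\in\ker\chi$, we have $\|h\alpha(x,\gamma)\|\le R$ with probability greater than $\frac9{10}$. For each such $\gamma$, the variable $\alpha(\cdot,\gamma)$ lies in some compact subset of $\{\|h\|\le R\}$ with probability at least $\frac9{10}$.

By Lemma \ref{lemma:box}(3), there is thus a single $t$ such that each $\gamma\in\ker\chi$ satisfies $p_{r,t}(\gamma)\ge\frac9{10}$ for all large $r$. Increase $t$ so that Lemma \ref{lemma:count}(2) also holds, and let
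$$\mathcal A_r=\{\gamma^{\pm1}:\gamma\in H,\ p_{r,t}(\gamma)\ge\tfrac9{10}\}.$$
By the cocycle identity and Lemma \ref{lemma:box}(1), there is $t'$ independent of $r$ such that $p_{r,t'}\ge\frac12$ on $\mathcal A_r^5$. Lemma \ref{lemma:count} now gives $\#\mathcal A_r^5\le C\#\mathcal A_r$ for all large $r$.

By Corollary \ref{cor:bgt}, the finitely generated subgroups of $\ker\chi$ are virtually nilpotent of bounded Hirsch length. So $\ker\chi$ is elementary amenable of finite Hirsch length. Since $H_0/\ker\chi$ is finitely generated abelian and $H/H_0$ is finite, the same is true of $H$. The last assertion follows from Theorem \ref{thm:hl}.
\end{proof}

A locally finite subgroup of a virtually torsion-free group is finite, and so we obtain the following.

\begin{corollary}
Among finitely generated virtually torsion-free groups, being virtually solvable of finite Pr\"ufer rank is invariant under integrable measure equivalence.
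\end{corollary}

\begin{thebibliography}{DKLT}

\bibitem[A]{a}
T. Austin (appendix by L. Bowen), Integrable measure equivalence for groups of polynomial growth, {\it Groups Geom. Dyn.}, Vol. 10 (2016), 117-154.

\bibitem[BFS]{bfs}
U. Bader, A. Furman and R. Sauer, Integrable measure equivalence and rigidity of hyperbolic lattices, {\it Invent. Math.}, Vol. 194 (2013), 313-379.

\bibitem[B]{b}
A. Borel, {\it Linear Algebraic Groups}, second edition, Springer, New York (1991).

\bibitem[BGT]{bgt}
E. Breuillard, B. Green and T. Tao, The structure of approximate groups, {\it Publ. Math. IH\'ES}, Vol. 116 (2012), 115-221.

\bibitem[CT]{ct}
Y. Cornulier and R. Tessera, On the vanishing of reduced 1-cohomology for Banach representations, {\it Ann. Inst. Fourier}, Vol. 70 (2020), 1951-2003.

\bibitem[DKLT]{dklt}
T. Delabie, J. Koivisto, F. Le Ma\^itre and R. Tessera, Quantitative measure equivalence between amenable groups, {\it Ann. H. Lebesgue}, Vol. 5 (2022), 1417-1487.

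\bibitem[EFW]{efw}
A. Eskin, D. Fisher and K. Whyte, Coarse differentiation of quasi-isometries II: Rigidity for Sol and lamplighter groups, {\it Ann. of Math.}, Vol. 177 (2013), 869-910.

\bibitem[FM]{fm}
B. Farb and L. Mosher, Quasi-isometric rigidity for the solvable Baumslag-Solitar groups, II, {\it Invent. Math.}, Vol. 137 (1999).

\bibitem[F]{f}
A. Furman, Gromov's measure equivalence and rigidity of higher rank lattices, {\it Ann. of Math.}, Vol. 150 (1999), 1059-1081.

\bibitem[Gr]{gr}
M. Gromov, Groups of polynomial growth and expanding maps, {\it Publ. Math. IH\'ES}, Vol. 53 (1981), 53-73.

\bibitem[Gu]{gu}
Y. Guivarc'h, Croissance polynomiale et p\'eriodes des fonctions harmoniques, {\it Bull. Soc. Math. France}, Vol. 101 (1973), 333-379.

\bibitem[HL]{hl}
J. A. Hillman and P. A. Linnell, Elementary amenable groups of finite Hirsch length are locally-finite by virtually-solvable, {\it J. Austral. Math. Soc. Ser. A}, Vol. 52 (1992), 237-241.

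\bibitem[LY]{ly}
F. Ledrappier and L.-S. Young, The metric entropy of diffeomorphisms I, {\it Ann. of Math.}, Vol. 122 (1985), 509-539.

\bibitem[LR]{lr}
J. C. Lennox and D. J. S. Robinson, {\it The Theory of Infinite Soluble Groups}, Oxford University Press, Oxford (2004).

\bibitem[MS]{ms}
C. C. Moore and K. Schmidt, Coboundaries and homomorphisms for non-singular actions and a problem of H. Helson, {\it Proc. London Math. Soc.}, Vol. 40 (1980), 443-475.

\bibitem[O]{o}
OpenAI, Quasi-isometric recognition of virtually polycyclic groups, preprint, September 2026, github.com/openai/math.

\bibitem[OW]{ow}
D. Ornstein and B. Weiss, Ergodic theory of amenable group actions I: The Rohlin lemma, {\it Bull. Amer. Math. Soc.}, Vol. 2 (1980), 161-164.

\bibitem[P]{p}
I. Peng, Coarse differentiation and quasi-isometries of a class of solvable Lie groups II, {\it Geom. Topol.}, Vol. 15 (2011), 1927-1981.

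\bibitem[R]{r}
M. S. Raghunathan, {\it Discrete Subgroups of Lie Groups}, Springer, New York (1972).

\bibitem[S]{s}
Y. Shalom, Harmonic analysis, cohomology, and the large-scale geometry of amenable groups, {\it Acta Math.}, Vol. 192 (2004), 119-185.

\bibitem[TWh]{twh}
J. Taback and K. Whyte, The large-scale geometry of some metabelian groups, {\it Michigan Math. J.}, Vol. 52 (2004), 205-218.

\bibitem[TWo]{two}
J. Taback and P. Wong, Twisted conjugacy and quasi-isometry invariance for generalized solvable Baumslag-Solitar groups, arXiv:math/0601271 (2006).

\bibitem[W]{w}
B. A. F. Wehrfritz, On elementary amenable groups of finite Hirsch number, {\it J. Austral. Math. Soc. Ser. A}, Vol. 58 (1995), 219-221.

\end{thebibliography}
\end{document}
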